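\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Gapped Quantum Liquids and Unitary TQFT's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a spin system defined by a local rule on triangulated $n$-spheres, $n\ge2$, with a unique gapped ground state whose gap survives local retriangulation. We show that it determines an $(n+1)$-dimensional unitary topological quantum field theory, up to phases. The state space of a closed $n$-manifold consists of the states which look locally like the ground state on the sphere. Neither commuting terms, frustration-freeness, nor any topological order condition is assumed.
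\end{abstract}
\maketitle

\section{Introduction}

In \cite{Sa}, extending work of Durhuus and Jonsson \cite{DJ}, Sawin reduces unitary TQFT's to the indecomposable ones, which have a single state on the sphere. A main reason to care about these theories is the belief that they describe gapped quantum systems at long distances. This is expected whenever the system has a unique vacuum and is a \emph{liquid}, meaning that its lattice can be changed adiabatically \cite{ZW,SM}. In the mathematical literature the belief is usually made into the definition of a topological phase \cite{FNWW,RW}.

The closest results toward a proof begin with exact identities among entanglement entropies. From these, Shi, Kato and Kim derive fusion rules \cite{SKK}, and Shi, Huang and McGreevy construct states on certain closed manifolds \cite{SHM}. Kim and Ranard identify such states in the plane with string-nets, given a gapped boundary \cite{KR}. The identities are not expected to hold exactly when the correlation length is nonzero. Del Zotto, Gadde and Putrov conjecture a formula for partition functions in terms of the ground state \cite{DGP}. To our knowledge, the axioms of a TQFT have not been derived from a spectral gap in any dimension $n\geq2$.

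In this paper we derive them in all these dimensions. We assume that a finite range Hamiltonian has a unique gapped ground state on triangulated $n$-spheres, and that each local change of triangulation can be made along a gapped path. We assume nothing about other manifolds. We prove that on a finely triangulated closed $n$-manifold $Y$, the states which look locally like the vacuum form a finite-dimensional space $V(Y)$, independent of the triangulation. Every cobordism gives a linear map between these spaces, and the maps satisfy the axioms of a unitary TQFT up to phases. In particular, $Y\mapsto\operatorname{End}V(Y)$ is an indecomposable unitary TQFT in the exact sense of \cite{Sa}.

The main difficulty is to show that the amplitude for creating and cancelling a pair of handles stays away from zero as the mesh shrinks. For $n=2$ this amounts to finiteness of the total quantum dimension. If the amplitude tended to zero, a manifold of volume $g$ would carry about $g!$ orthogonal states, whereas a renormalization argument allows only $C^g$. This comparison is modelled on the algebraic argument of Etingof and Penneys \cite{EP}, and the renormalization circuit on that of Swingle and McGreevy \cite{SM}. Our use of Uhlmann's theorem follows the theory of locally correctable codes \cite{FHKK}.

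Section 2 defines gapped liquids and proves two properties of their ground states. Section 3 studies locally vacuum states, and Section 4 constructs surgery maps. Section 5 proves that handles cancel with nonzero amplitude. Section 6 assembles the TQFT, using Juh\'asz's presentation of the cobordism category, and compares $V(Y)$ with the spectrum of the Hamiltonian. Section 7 contains examples and remarks.

\section{Gapped Liquids and Lattices}

Fix $n\ge2$. A \emph{triangulation} is a closed oriented combinatorial $n$-manifold in which the vertices of each simplex are ordered, compatibly with faces. Its \emph{degree} is the largest number of simplices containing a vertex. Each simplex is a \emph{site}, and carries a copy of $\CC^q$ with a marked unit vector $|0\rangle$. A \emph{move} of size at most $\Delta$ replaces the interior of a combinatorial $n$-ball by the interior of another with the same boundary, both balls having at most $\Delta$ simplices. Pachner moves are examples.

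\begin{definition}\label{liquid}
A \emph{schema} assigns to each triangulation $K$ a Hamiltonian $H_K=\sum_v h_v$. The term $h_v$ acts on the sites within a fixed graph distance of the vertex $v$, and depends only on the isomorphism type of that neighborhood.

A schema is a \emph{gapped liquid} if for every $\Delta$ there is a $\gamma>0$ with the following property. Let $K$ and $K'$ be PL $n$-spheres of degree at most $\Delta$, related by a move of size at most $\Delta$. Let $H_K$ and $H_{K'}$ act on the sites of both, adding $1-|0\rangle\langle0|$ at each unused site. Then they are joined by a piecewise smooth path $H(t)$, $0\le t\le1$, such that
\begin{enumerate}
\item[(i)] $dH/dt$ has norm at most $1/\gamma$ and acts within distance $1/\gamma$ of the move;
\item[(ii)] the lowest eigenvalue of $H(t)$ is simple and lies at least $\gamma$ below the others.
\end{enumerate}
\end{definition}

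We fix a gapped liquid, and write $\Omega_K$ for the ground state on a sphere $K$. Two standard consequences of the gap will be used. The constants in them depend only on the schema and $\Delta$.

\smallskip
\noindent(A) \cite{HW,BMNS} \emph{For each move and each $r$, some unitary acting within distance $r$ of the move takes $\Omega_K\otimes|0\rangle$ to within $\epsilon(r)$ of $\Omega_{K'}\otimes|0\rangle$, where $\epsilon(r)$ decays faster than any power of $r$.}
\smallskip

Indeed, the ground state of $H(t)$ is transported by the generator $\int f(s)e^{isH}(dH/dt)e^{-isH}ds$, where $f$ decays faster than any power. The Lieb--Robinson bound holds on any graph of bounded degree, and lets us truncate this generator at distance $r$.

\smallskip
\noindent(B) \cite{HK} \emph{If $A$ and $B$ have norm one and act on sets of sites $X$ and $X'$ at distance $r$, their connected correlation in $\Omega_K$ is at most $C|X||X'|e^{-r/C}$.}
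\smallskip

Now let $Y$ be a closed oriented PL manifold. Choose a triangulation $T$, and give $Y$ the metric which makes its simplices regular.

\begin{definition}
A \emph{lattice} on $Y$ is a sequence of triangulations $K_L$ of $Y$ for which there is a constant $C$ as follows. The simplices of $K_L$ have diameter at most $C/L$, and $K_L$ and $T$ have a common subdivision in which every ball of radius $1/L$ meets at most $C$ simplices.
\end{definition}

The edgewise subdivisions of $T$ form a lattice. By intersecting simplices and subdividing barycentrically, we see that the definition does not depend on $T$, and that two lattices have a common subdivision which is a lattice.

A lattice on a smooth manifold includes the choice of a compatible PL structure. We use Whitehead's theorem in its relative form \cite[\S10]{Mu}. A compatible structure given near a compact set extends to the whole manifold, and two which agree near a compact set differ by a PL homeomorphism equal to the identity near that set.

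Two lattices \emph{agree near} a compact set $X$ if they coincide on a fixed neighborhood of $X$ for all large $L$. A lattice \emph{near $X$} is defined like a lattice, using finite complexes which cover a fixed neighborhood of $X$.

\begin{lemma}\label{splice}
(a) A lattice near $X$ extends to a lattice on $Y$.

(b) Suppose two lattices with the same PL structure agree near $X$. Then $K_L$ and $K'_L$ are joined by $O(L^n)$ moves of bounded size outside a fixed neighborhood of $X$, through triangulations of bounded degree and mesh $O(1/L)$.
\end{lemma}

\begin{proof}
Let $K''$ be a lattice subdividing $K$, and let $S$ be a set of vertices of $K$. Define a subdivision $K(S)$ as follows. Simplices with no vertex in $S$ are left alone. Those with all vertices in $S$ are subdivided as in $K''$. The others are coned from their barycenters in order of increasing dimension, each new vertex coming last in the ordering. Adding one vertex to $S$ changes only the interior of its star, so it is a move of bounded size. The vertices may be added in any order.

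For (b), let $K''$ be a common subdivision. Let $S$ and $S'$ be the vertices of $K$ and $K'$ outside a small neighborhood of $X$. Then $K(S)=K'(S')$.

For (a), extend the PL structure and choose any lattice $K'$ on $Y$. Let $K''$ be a common subdivision where both are defined. Take neighborhoods $N_1\Subset N_2$ of $X$ well inside that region. Let $S$ be the vertices of $K$ outside $N_1$, and $S'$ those of $K'$ inside $N_2$. Both $K(S)$ and $K'(S')$ equal $K''$ on a shell between $N_1$ and $N_2$, so they can be glued.
\end{proof}

From now on, vectors, operators and scalars are bounded sequences indexed by $L$. A sequence is \emph{negligible} if it is $O(L^{-p})$ for every $p$. We write $\approx$ for equality up to negligible error, using the trace norm for density matrices.

We place each site at the barycenter of its simplex, and regard its $\CC^q$ as a subspace of $\ell^2$. Let $\cH(X)$ be the tensor product of these copies of $\ell^2$ over the sites in $X$. A vector may have a further tensor factor, its \emph{environment}. Its reduced density matrix on $X$ is $\rho_X(\xi)$. By Uhlmann's theorem \cite{U}, if $\xi\in\cH(X)\otimes\cE$ and $\xi'\in\cH(X)\otimes\cE'$ satisfy $\rho_X(\xi)\approx\rho_X(\xi')$, then $\xi'\approx u\xi$ for a unitary $u:\cE\to\cE'$. Here $\cE$ and $\cE'$ are separable and infinite-dimensional.

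\begin{proposition}\label{sphere}
Let $\Omega$ be the ground state for a lattice on $S^n$.

(a) Up to negligible error, $\rho_X(\Omega)$ depends only on the lattice near the compact set $X$.

(b) If $X$ and $X'$ are disjoint compact sets, then $\rho_{X\cup X'}(\Omega)\approx\rho_X(\Omega)\otimes\rho_{X'}(\Omega)$.
\end{proposition}

\begin{proof}
For (a), Whitehead's theorem lets us assume that the two lattices have the same PL structure. Lemma \ref{splice} joins them by $O(L^n)$ moves, each at graph distance at least $cL$ from $X$. Now apply (A).

For (b), choose a PL hypersurface $\Sigma$ separating $X$ from $X'$, with a collar $\Sigma\times[-1,2]$ missing both. By (a) and Lemma \ref{splice}, we may assume that the lattice on the collar is pulled back from $\Sigma\times\RR/\mathbb Z$. Let $K^j$ be obtained by inserting $j$ more periods. Squeezing two periods into one exhibits $K^1$ as a lattice which differs from $K^0$ only inside $\Sigma\times(0,1)$. So $O(L^n)$ moves there lead from $K^0$ to $K^1$. The same moves lead from $K^j$ to $K^{j+1}$.

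Take $j=L^{n+1}$. We have made polynomially many moves at distance at least $cL$ from $X\cup X'$, so the state on this set has changed negligibly. But $X$ and $X'$ are now at distance at least $L^{n+1}$, and contain $O(L^n)$ sites. Expanding in matrix units and using (B), we bound the trace distance from the product state by $e^{O(L^n)}e^{-L^{n+1}/C}$.
\end{proof}

\section{Locally Vacuum States}

Manifolds are now smooth and oriented, and carry lattices. Let $X\subset Y$ be compact, and let $e$ be an orientation-preserving embedding of a neighborhood of $X$ onto a proper subset of $S^n$. Extend the lattice near $e(X)$ over $S^n$, and let $\sigma^e_X$ be the restriction of the ground state to $X$. By Proposition \ref{sphere} the extension does not matter. Nor does composing $e$ with an orientation-preserving diffeomorphism of $S^n$.

We say $\xi$ is \emph{$e$-vacuum on $X$} if $\rho_X(\xi)\approx\norm{\xi}^2\sigma^e_X$. A \emph{patch} is a finite disjoint union of smooth closed $n$-discs. On a patch the choice of $e$ is irrelevant, by the disc theorem, and we say simply \emph{vacuum}.

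\begin{definition}
A vector is \emph{locally vacuum} on an open set if each point of the set is interior to a disc on which it is vacuum. We write $\cV(Y)$ for the vectors, with arbitrary environment, which are locally vacuum on $Y$.
\end{definition}

\begin{lemma}\label{scalar}
Let $X\subset\Int X^+$, with both sets compact and $e$ defined near $X^+$. There is a projection $P$ supported in $X^+$ such that
\begin{enumerate}
\item[(i)] $P\xi$ is $e$-vacuum on $X$ for every $\xi$;
\item[(ii)] $P\xi\approx\xi$ if $\xi$ is $e$-vacuum on $X^+$;
\item[(iii)] $PAP=\tr(\sigma^e_XA)P$ for every $A$ supported in $X$.
\end{enumerate}
In particular, if $A$ is supported in $X$ and both $\xi$ and $A\xi$ are $e$-vacuum on $X^+$, then $A\xi\approx\tr(\sigma^e_XA)\xi$.
\end{lemma}

\begin{proof}
On the sphere, $X$ is uncorrelated with the complement of $\Int X^+$. So Uhlmann's theorem gives a unitary $w$, from the sites between them to a product $\cE_1\otimes\cE_2$, with $w\Omega\approx\phi\otimes\phi'$. Here $\phi\in\cH(X)\otimes\cE_1$ purifies $\sigma^e_X$. Put $P=w^*(|\phi\rangle\langle\phi|\otimes1)w$. Then (i) and (iii) are immediate. Part (ii) holds because $P\Omega\approx\Omega$ and $\norm{(1-P)\xi}$ depends only on $\rho_{X^+}(\xi)$. The last statement follows from $A\xi\approx PAP\xi$.
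\end{proof}

These projections show that linear combinations of locally vacuum vectors are locally vacuum, and that an operator supported outside an open set preserves the property on that set. With Proposition \ref{sphere}(b), they also show that a vector which is vacuum near each disc of a patch is vacuum on the patch.

Suppose two lattices agree near the complement of the interior of a patch $D$. Embed a neighborhood of $D$ in $S^n$, and extend both lattices in the same way. By Proposition \ref{sphere}(a) and Uhlmann's theorem, there is a unitary $u$ supported in $D$ with $u\Omega\approx\Omega'$. We call $u$ a \emph{gate}.

\begin{lemma}\label{gate}
If $D\subset X$, a gate on $D$ takes vectors which are $e$-vacuum on $X$ to vectors which are $e$-vacuum on $X$ for the new lattice.
\end{lemma}

\begin{proof}
Let $\Omega_1$ and $\Omega_1'$ be sphere states defining the two versions of $\sigma^e_X$, for lattices which agree off $D$. Let $u_1$ be the gate built from them. On a slightly larger patch, $\Omega_1$ has the same state as $\Omega$, so $u\Omega_1$ is vacuum there. Applying Lemma \ref{scalar} to $uu_1^*$ and $\Omega_1'$ gives $u\Omega_1\approx\Omega_1'$ up to a phase. Finally, $\rho_X(u\xi)$ depends only on $\rho_X(\xi)$.
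\end{proof}

Any two lattices $\lambda$ and $\lambda'$ are joined by gates. Indeed, suppose they agree near a compact set $F$, and choose patches $D_i$ and compact sets $D_i^-\subset\Int D_i$ which together with $F$ cover $Y$. Put $\lambda_0=\lambda$. By Lemma \ref{splice} there is a lattice $\lambda_i$ agreeing with $\lambda_{i-1}$ near $Y\setminus\Int D_i$, and with $\lambda'$ near $F\cup D_1^-\cup\dots\cup D_i^-$. The last one is $\lambda'$.

A product of local unitaries has \emph{spread} at most $\eta$ if every chain of them, taken in order and with consecutive supports overlapping, has diameter at most $\eta$. Conjugation by it or by its inverse then enlarges supports by at most $\eta$. We can cover any compact set by $n+1$ patches with arbitrarily small components, so a change of lattice can be made with arbitrarily small spread.

\begin{lemma}\label{transport}
Let an open set $O$ be covered by the interiors of discs in $O$. Let $\varphi$ be a diffeomorphism of $O$, isotopic to the identity with compact support. Let $X\subset O$ be compact and $X'$ a neighborhood of $\varphi(X)$. Then there is a unitary $U$, supported in finitely many of the discs, which conjugates operators supported in $X$ to operators supported in $X'$, and which satisfies $U\xi\approx\xi$ whenever $\xi$ is vacuum on those discs.
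\end{lemma}

\begin{proof}
By fragmentation of isotopies we may assume that $\varphi$ is supported inside one disc $D$ of the cover. Pass from the lattice $\lambda$ to $\varphi^*\lambda$ by gates inside $D$, with small spread. Then return to $\lambda$ by relabelling the sites with $\varphi$. The resulting unitary moves supports as required. It preserves the vacuum on $D$ by Lemma \ref{gate}. By Lemma \ref{scalar} it acts on such vectors by a phase, which we divide out.
\end{proof}

\begin{proposition}\label{isotopy}
Let $\xi$ be locally vacuum on $O$, and let $e$ be defined on $O$. Suppose that $\xi$ is $e$-vacuum on $X_0\subset O$, and that the compact set $X$ can be isotoped within $O$ into $\Int X_0$. Then $\xi$ is $e$-vacuum on $X$. In particular, vectors in $\cV(Y)$ are vacuum on every patch, and gates preserve $\cV(Y)$.
\end{proposition}

\begin{proof}
Lemma \ref{transport} gives a unitary which fixes both $\xi$ and $\Omega$, and carries operators on $X$ to operators on $X_0$. This proves the first statement. Any disc can be shrunk within a neighborhood of itself, which gives the statement about patches. A gate preserves the vacuum near its patch by Lemma \ref{gate}, and preserves the locally vacuum property off its support.
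\end{proof}

\begin{proposition}\label{canonical}
Any two products of gates from $\lambda$ to $\lambda'$ agree on $\cV(Y)$ up to a phase. Thus diffeomorphisms act on $\cV(Y)$ up to phases, and those isotopic to the identity act trivially. Every vector in $\cV(S^n)$ is $\approx\Omega\otimes\zeta$, with $\zeta$ in the environment.
\end{proposition}

Here and below, such phases do not depend on the vector.

\begin{proof}
We must show that a loop of gates $\lambda_0,\dots,\lambda_r=\lambda_0$ acts by a phase. If all its gates lie in one patch, this is Lemma \ref{scalar}.

In general, suppose all the $\lambda_i$ agree with $\lambda_0$ near a compact set $F$, at first empty. Let $E$ be a disc and $E^-\subset\Int E$ a compact set. By the one-patch case, we may replace each gate by a product of gates on very small discs, keeping the agreement near $F$. Each small disc then lies in one patch with $E$. Choose lattices $\mu_i$ agreeing with $\lambda_i$ near $Y\setminus\Int E$ and with $\lambda_0$ near $F\cup E^-$, taking $\mu_0=\mu_r=\lambda_0$.

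The lattices $\lambda_{i-1},\lambda_i,\mu_{i-1},\mu_i$ agree outside one patch, so a square of gates between them commutes up to a phase. We may therefore replace our loop by the loop of the $\mu_i$, and $F$ by $F\cup E^-$. After finitely many steps $F=Y$. Then each gate is by itself a loop in one patch.

A diffeomorphism acts by relabelling sites and then changing the lattice. The proof of Lemma \ref{transport} shows that it acts by a phase if it is isotopic to the identity.

Finally, let $\xi\in\cV(S^n)$ and let $D$ be a disc. Since $\xi$ is vacuum on the complementary disc, $\xi\approx w\Omega$ for a bounded map $w:\cH(D)\to\cH(D)\otimes\cE$. With $P$ and $\phi$ as in Lemma \ref{scalar} for $X=D$, we get $\xi\approx PwP\Omega\approx\Omega\otimes\langle\phi|w|\phi\rangle$.
\end{proof}

\section{Surgery}

Let $a$ be a framed $k$-sphere in $Y$, with $0\le k\le n-1$, and put $m=n-k$. It has an open tube $S^k\times\RR^m$, containing closed tubes $X_r$ of each radius $r$. The standard embedding of the tube in $S^n$, followed by a reflection if necessary, gives an orientation-preserving embedding $e_a$. We say $\xi$ is \emph{vacuum along $a$} if it is $e_a$-vacuum on every $X_r$. By Proposition \ref{isotopy}, one $r$ suffices when $\xi$ is locally vacuum on the tube.

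This condition is unaffected by reparametrizing the tube with $O(k+1)\times O(m)$. On $\cV(Y)$ it is preserved by changes of lattice, since we can use gates which either lie in the tube or miss its core. By Proposition \ref{canonical} it then depends only on the isotopy class of $a$. Call $a$ \emph{trivial} if $e_a$, restricted to a thin tube, extends to an embedding of a patch. Every vector in $\cV(Y)$ is vacuum along a trivial sphere.

\begin{lemma}\label{project}
Let $P_a$ be the projection of Lemma \ref{scalar} for $X_1\subset X_2$. It preserves $\cV(Y)$, and acts there as the orthogonal projection onto the vectors which are vacuum along $a$.
\end{lemma}

\begin{proof}
Let $\xi\in\cV(Y)$, and let $P'$ be the projection for $X_r\subset X_{r+1}$, where $r\ge2$. By Lemma \ref{scalar}, $P_aP'\approx P'$. Lemma \ref{transport} gives a unitary $U$ fixing $\xi$ and $\Omega$ such that $P''=UP'U^*$ is supported in $X_1$. Since $P''$ fixes $\Omega$, it fixes every vector which is $e_a$-vacuum on $X_1$. Thus $P''P_a\approx P_a$.

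Up to negligible errors, we now have $\norm{P_a\xi}\le\norm{P''\xi}=\norm{P'\xi}$ and
$$\norm{P_a\xi-P'\xi}^2=\norm{P_a\xi}^2-\norm{P'\xi}^2.$$
So $P_a\xi\approx P'\xi$, which is $e_a$-vacuum on $X_r$. As $r$ was arbitrary, $P_a\xi$ is vacuum along $a$. It is locally vacuum outside $X_2$ as well. Vectors which are vacuum along $a$ are fixed, by Lemma \ref{scalar}(ii).
\end{proof}

Let $Y(a)$ be the result of surgery on $a$, and $a'$ the dual framed $(m-1)$-sphere in it. Choose lattices on $Y$ and $Y(a)$ which agree outside compact subsets of the tubes. A \emph{surgery unitary} is a unitary $u$, supported in such subsets, which takes vectors vacuum along $a$ to vectors vacuum along $a'$. This just says that $u$ conjugates the vacuum density matrices on large closed tubes into one another. Hence $u^*$ is a surgery unitary for $a'$. When $u$ exists we put
$$T_a=uP_a:\cV(Y)\to\cV(Y(a)).$$

\begin{lemma}\label{surgery}
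(a) Up to a phase, $T_a$ is independent of $u$ and of the lattices, and $T_{a'}$ is its adjoint.

(b) Suppose $\cV(S^k\times S^m)$ contains a unit vector $\Theta$, without environment, which is vacuum along $S^k\times\mathrm{pt}$. Then surgery unitaries exist for all framed spheres of dimensions $k$ and $m-1$.
\end{lemma}

\begin{proof}
If $u$ and $u_1$ are surgery unitaries, then $u_1^*u$ preserves the vectors which are vacuum along $a$. It acts on them by a phase, by Lemma \ref{scalar}. Two choices of lattices are joined by gates of two kinds. First we change the lattices outside a large closed tube, using the same gates on $Y$ and $Y(a)$; these commute with $uP_a$. Then we use gates inside the tubes. These intertwine the projections of Lemma \ref{project}, and turn one surgery unitary into another by Lemma \ref{gate}. Taking $u^*$ for $a'$ gives the adjoint. This proves (a).

For (b), suppose the given lattices agree near the complement of $\Int X_2$. Copy the first, near $X_3$, onto the tube of $S^k\times\mathrm{pt}$ in $S^k\times S^m$. Surgery on this sphere gives $S^n$, and we copy the second lattice there. Extend both in the same way.

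The complement of $\Int X_2$ in $S^k\times S^m$ is a tube about a sphere isotopic to $S^k\times\mathrm{pt}$, and it is standardly embedded in the surgered manifold $S^n$. So $\Theta$ and $\Omega$ have the same state on it. Uhlmann's theorem gives a unitary $u$ on the remaining sites with $u\Theta\approx\Omega$. It takes the $e_a$-vacuum on $X_3$ to the $e_{a'}$-vacuum on the corresponding tube. By Proposition \ref{isotopy} it is a surgery unitary. Finally, every framed $(m-1)$-sphere is dual to a framed $k$-sphere.
\end{proof}

For $k=0$ we can take $\Theta=\Omega\otimes\Omega$. Now let $1\le k\le n-1$, and suppose surgery unitaries exist in dimension $k-1$, hence also in dimension $m$. In $S^k\times S^m$ put $a=S^k\times\mathrm{pt}$ and $b=\mathrm{pt}\times S^m$. Surgery on $b$ gives $S^n$, in which $b'$ is trivial. Thus $\Theta_b=T_{b'}\Omega$ is a unit vector. By Proposition \ref{canonical}, up to a phase it is the only one in $\cV(S^k\times S^m)$ which is vacuum along $b$ and has no environment. Define
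$$c_k=\norm{P_a\Theta_b}.$$
Up to negligible error, this sequence does not depend on the lattice.

\begin{lemma}\label{once}
Let a framed $k$-sphere $a$ and a framed $m$-sphere $b$ in $Y$ meet transversely in one point. If $\xi\in\cV(Y)$ is vacuum along $b$, then $\norm{P_a\xi}\approx c_k\norm{\xi}$.
\end{lemma}

\begin{proof}
A neighborhood $N$ of $a\cup b$ is a punctured $S^k\times S^m$, with its two standard framed spheres. Surgery on $b$ turns $N$ into a disc. If $u$ is a surgery unitary for $b$ supported in $N$, then $u\xi$ is vacuum on this disc. The same is true of $u\Theta_b$. So $\xi$ and $\norm{\xi}\Theta_b$ have the same state on $N$.
\end{proof}

\section{Counting States and Cancelling Handles}

We will show that $c_k$ stays away from zero. This uses the finiteness of $q$ at every scale down to the lattice spacing.

\begin{lemma}\label{circuit}
Given a lattice on $S^n$ and $\eta>0$, there are products $U_L$ of local unitaries, of spread at most $\eta$, with the following property. They act on the sites $\CC^q$ of $K_L$ and on $O(L^n)$ further such sites placed in $S^n$. In the state $U_L(\Omega\otimes|0\rangle)$, the sum of the entropies of the individual sites is bounded independently of $L$.
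\end{lemma}

\begin{proof}
Join $K_\ell$ to $K_{\lceil\ell/2\rceil}$ through a common subdivision, as in Lemma \ref{splice}. Implement each move by (A), with $r=\ell^{1/(2n+2)}$. Each new simplex gets a fresh site, and the site of a deleted simplex is not touched again. Each unitary acts on a set of diameter $O(r/\ell)$.

The moves are indexed by vertices, which we may take in any order. Color the vertices with $O(r^n)$ colors so that unitaries of the same color have disjoint supports, and take one color at a time. The spread of this stage is $O(r^{n+1}/\ell)=O(\ell^{-1/2})$. Its error is negligible in $\ell$.

Start at $\ell=L$, and repeat until $\ell\le L_0$. The total spread is $O(L_0^{-1/2})$, which is at most $\eta$ for a suitable constant $L_0$. The error accumulated by the end of stage $\ell$ is $O(\ell^{-n-2})$, uniformly in $L$. The $O(\ell^n)$ sites deleted at that stage are this close to $|0\rangle$, so their entropies sum to $O(1/\ell)$. The sum over all stages is bounded, and only $O(L_0^n)$ other sites remain.
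\end{proof}

\begin{lemma}\label{growth}
Let $F_0\subset O_0$ be a compact set and an open set in a manifold with a lattice. There is a constant $C$ as follows. Let $O\to O_0$ be a $d$-fold covering, with the lifted lattice, and let $F$ be the preimage of $F_0$. Suppose $N$ unit vectors are locally vacuum on $O$, and that along a subsequence of $L$ the pairwise fidelities of their states on $F$ tend to zero. Then $N\le C^d$.
\end{lemma}

\begin{proof}
Cover $F_0$ by compact sets $F_1,\dots,F_s$, interior to discs $D_j\subset O_0$. Choose $\eta$ so that $D_j$ contains the $2s\eta$-neighborhood of $F_j$. After a negligible change of the vectors, all the sites over these discs lie in $\CC^q$.

Let $J$ be a classical register which selects one of the $N$ vectors uniformly, and write $I(J:X)$ for its mutual information with the sites in $X$. Along the subsequence, a measurement on $F$ determines $J$ with error tending to zero \cite{BK}. Hence $I(J:F)\to\log N$.

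Let $G_j$ be the preimage of the $2(s-j)\eta$-neighborhood of $F_1\cup\dots\cup F_j$. Write $G_j=G\cup X$, where $X$ is the part coming from $F_j$ and $G$ the part coming from the earlier sets. Embed $D_j$ in $S^n$ and apply Lemma \ref{circuit}, with spread at most $\eta$ in the metric of $D_j$. Keep only the unitaries supported in $D_j$, and apply them on each of its $d$ lifts.

Let primes denote $\eta$-neighborhoods, including the added sites. The output on a site of $X'$ depends only on the input on one lift of $D_j$, which is the vacuum. It is unaffected by the omitted unitaries. So every subset of $X'$ has output entropy at most $dC_j$, where $C_j$ is independent of $L$ and of the covering. Use the bound on the spread twice, together with the inequality $I(J:A\cup B)\le I(J:A)+2S(B)$. This gives
\begin{align*}
I(J:G_j)&\le I_{\rm out}(J:G'\cup X')\\
&\le I_{\rm out}(J:G')+2dC_j\le I(J:G_{j-1})+2dC_j.
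\end{align*}
Since $G_0$ is empty and $G_s\supset F$, we conclude that $\log N\le2d\sum_jC_j$.
\end{proof}

\begin{proposition}\label{nonzero}
Surgery unitaries exist for framed spheres of every dimension from $0$ to $n-1$. For $1\le k\le n-1$ we have $c_k\approx c_{n-k}$ and $\liminf_Lc_k>0$.
\end{proposition}

\begin{proof}
Let $1\le k\le n/2$, and assume that surgery unitaries exist in dimension $k-1$. It suffices to prove $\liminf c_k>0$. For then $P_a\Theta_b/c_k$ satisfies the hypothesis of Lemma \ref{surgery}(b), and induction gives surgery unitaries in all dimensions. Once they exist, $c_k\approx|\langle\Theta_a,\Theta_b\rangle|\approx c_{n-k}$. So suppose that $c_k\to0$ along a subsequence, and take all limits along it.

First let $n=2$. The surface $\Sigma_g$ contains $g$ nonseparating curves which meet pairwise in one point. For instance, take curves through the center of the $4g$-gon with opposite sides identified. Surgery on any of them gives $\Sigma_{g-1}$, so the vectors which are vacuum along it form an isometric copy of $\cV(\Sigma_{g-1})$. By Lemma \ref{once}, these $g$ copies are asymptotically orthogonal. By induction, $\cV(\Sigma_g)$ contains $g!$ asymptotically orthogonal unit vectors without environment. But $\Sigma_g$ is a $(g-1)$-fold cover of $\Sigma_2$, so this contradicts Lemma \ref{growth} for large $g$.

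Now let $n\ge3$, so that $m\ge2$. In $S^k\times S^m$, let $b=\{z\}\times S^m$. Choose a small open disc $\delta\subset S^k$ away from $z$, and an arc $\alpha\subset S^m$. Then $(S^k\setminus\delta)\times\alpha$ is a $(k+1)$-disc, so its boundary $t$, with the induced framing, is a trivial sphere. It lies in a regular neighborhood of $(S^k\times\partial\alpha)\cup(\delta\times\alpha)$. This neighborhood is a boundary connected sum of two copies of $Q=S^k\times D^m$. It meets $b$ in their two cocores $\{z\}\times D^m$, and $t$ meets each cocore once.

Let $Y$ be the connected sum of $g$ copies of $S^k\times S^m$, with spheres $b_i$ and $t_i$ as above. Performing $g$ trivial surgeries on $\Omega$ gives a unit vector $\Theta\in\cV(Y)$ which is vacuum along every $b_i$. Join the $g$ neighborhoods by $g-1$ thin $1$-handles missing the $b_i$. We get a submanifold $M\subset Y$ which is a boundary connected sum of $2g$ copies of $Q$. Its cocores are matched in pairs, according to the sphere $b_i$ containing them.

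Since $m\ge2$, we may slide the $1$-handles in the complement of the cocores. Thus $M$ is a ball with $2g$ copies of $Q$ attached along discs in its boundary. These discs can be permuted by isotopy. So every permutation of the cocores is induced by an orientation-preserving diffeomorphism of $M$.

For each perfect matching $\pi$ of the cocores, choose such a diffeomorphism $\theta_\pi$ carrying $\pi$ to the given matching. Fix a lattice near $M$. For each $\pi$, give $Y$ a lattice extending its image under $\theta_\pi$, and pull $\Theta$ back to a vector $\xi_\pi$ near $M$. The rest of $Y$ serves as its environment.

If $\pi\ne\pi'$, choose a pair belonging to $\pi$ but not to $\pi'$, and let $t=\theta_\pi^{-1}(t_i)$ be the corresponding sphere in $M$. Since $t_i$ is trivial in $Y$, we have $P_t\xi_\pi\approx\xi_\pi$. On the other hand, $\theta_{\pi'}(t)$ meets exactly two cocores, once each, and they lie in different spheres $b_j$. So it meets some $b_j$ exactly once, and $\norm{P_t\xi_{\pi'}}\to0$ by Lemma \ref{once}. The $(2g-1)!!$ states on $M$ therefore have pairwise fidelities tending to zero.

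Finally, let $F_0\subset S^n$ be a boundary connected sum of $Q$ and $S^1\times D^{n-1}$, and let $O_0$ be a small collar neighborhood. The $2g$-fold cyclic cover of $F_0$ along this $S^1$ is the boundary connected sum of $M$ and $S^1\times D^{n-1}$. Each $\theta_\pi$ extends to an embedding in $Y$ of this cover together with its collar. Using the lifted lattice above, Lemma \ref{growth} gives $(2g-1)!!\le C^{2g}$ for all $g$. This is a contradiction.
\end{proof}

\section{The TQFT of a Gapped Liquid}

We use a theorem of Juh\'asz \cite[Theorems 1.7 and 1.8]{J}. To define a functor on the category of oriented $(n+1)$-dimensional cobordisms, it suffices to give a functor on closed $n$-manifolds and diffeomorphisms, and a morphism for surgery on each framed $k$-sphere, $-1\le k\le n$. Here $k=-1$ creates a copy of $S^n$ and $k=n$ removes one. The required relations are these.
\begin{enumerate}
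\item Diffeomorphisms isotopic to the identity act trivially.
\item The surgery morphisms are natural under diffeomorphisms.
\item Surgeries on disjoint spheres commute.
\item If the sphere of a second surgery meets the dual sphere of the first once transversely, the composite is the morphism of the cancelling diffeomorphism. This diffeomorphism is the identity away from the two surgeries.
\item Reflecting both factors of $S^k\times D^{n-k}$, for $k<n$, does not change the morphism.
\end{enumerate}

\begin{theorem}\label{main}
Fix a gapped liquid in dimension $n\ge2$. For each closed oriented $n$-manifold $Y$ with a lattice there are subspaces $V_L(Y)$ of the Hilbert space of $K_L$. For each oriented cobordism $W:Y\to Y'$ there is a bounded sequence of linear maps $Z_L(W):V_L(Y)\to V_L(Y')$. They have the following properties.
\begin{enumerate}
\item[(i)] A vector without environment is locally vacuum if and only if it lies in $V_L(Y)$ up to negligible error.
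\item[(ii)] For large $L$, the dimension of $V_L(Y)$ is independent of $L$ and of the lattice. It is $1$ for $S^n$, and $V_L(Y\sqcup Y')=V_L(Y)\otimes V_L(Y')$.
\item[(iii)] Up to phases and negligible errors, $Z_L$ is a symmetric monoidal functor and $Z_L(W^*)=Z_L(W)^*$, where $W^*$ is the reversed cobordism.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work in the category whose morphisms are operators taking $\cV(Y)$ to $\cV(Y')$. Two operators are identified if they agree on $\cV(Y)$ up to a phase and negligible errors. Diffeomorphisms act by Proposition \ref{canonical}.

For $k=-1$ let $T_a$ be tensor product with $\Omega$, and for $k=n$ let it be the adjoint of this. Put $c_0=c_n=1$, and arrange that $c_k=c_{n-k}$ exactly. Choose positive sequences $w_{-1},\dots,w_n$ with
$$w_{k-1}w_kc_k=1,\qquad w_k=w_{n-1-k}.$$
To do so, start with $w_{(n-1)/2}=1$ if $n$ is odd, or with $w_{n/2-1}=w_{n/2}=c_{n/2}^{-1/2}$ if $n$ is even, and solve outward. By Proposition \ref{nonzero} these sequences are bounded. Assign $w_kT_a$ to surgery on a $k$-sphere $a$.

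Relation (1) is Proposition \ref{canonical}. Relations (2) and (5) hold by the uniqueness in Lemma \ref{surgery}. Relation (3) holds because the operators have disjoint supports.

For (4), let the spheres be $a_1$ and $a_2$, of dimensions $k-1$ and $k$. By (1) and (2) we may isotope them into standard position. Both surgeries and the cancelling diffeomorphism then take place in a disc of $Y$, in which $a_1$ is trivial. After this identification, $T_{a_2}T_{a_1}$ is supported in a disc and preserves $\cV(Y)$. By Lemma \ref{scalar} it is a scalar. For $1\le k\le n-1$, the map $T_{a_1}$ preserves norms and $T_{a_2}$ then multiplies them by $c_k$, by Lemma \ref{once}. For $k=0$ or $n$ both steps preserve norms, by the triviality of $0$-spheres and by Proposition \ref{canonical}. In all cases the weights turn the scalar into a phase.

We thus have a functor $Z$. It takes disjoint unions of cobordisms to tensor products of operators, and permutations of components to permutations of factors, because this is true of the generators. Reversing a cobordism replaces each surgery by its dual. So $Z(W^*)$ is adjoint to $Z(W)$, by Lemma \ref{surgery} and the symmetry of the weights.

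It remains to find $V_L(Y)$. Let $\Psi\in\cV(Y\sqcup Y^*)$ and $\Phi:\cH(Y^*\sqcup Y)\to\CC$ represent the two bent cylinders, where $Y^*$ has the opposite orientation. Put
$$\Pi=(1\otimes\Phi)(\Psi\otimes1):\cH(Y)\to\cH(Y).$$
Its trace norm is at most $\norm{\Psi}\norm{\Phi}$, which is bounded. Functoriality gives $\Pi\xi\approx\xi$ for $\xi\in\cV(Y)$, after a change of phase. Also $\Pi\xi\in\cV(Y)$ for \emph{every} $\xi$, because $\Psi$ is locally vacuum on the first copy of $Y$ and $\Phi$ does not act there.

Hence $\Pi^2\approx\Pi$. The spectrum of $\Pi$ is therefore negligibly close to $\{0,1\}$. The spectral idempotent for the part near $1$ is $\approx\Pi$ and has bounded rank. Let $V_L(Y)$ be its range. A negligible change puts it inside the tensor product of the spaces $\CC^q$. This proves (i), and (iii) follows.

Because environments were allowed, $\cV(Y\sqcup Y')$ consists of the vectors fixed by both $\Pi\otimes1$ and $1\otimes\Pi'$. So we may take $V_L(Y\sqcup Y')$ to be the tensor product. Gates are unitary, so two lattices give the same dimension for large $L$. Applying this to the lattices $(K_L)$ and $(K_{L+1})$ shows that the dimension is eventually constant. The sphere was treated in Proposition \ref{canonical}.
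\end{proof}

Let $V(Y)$ and $Z(W)$ be the limits of $V_L(Y)$ and $Z_L(W)$ along a free ultrafilter. Give $\operatorname{End}V(Y)$ the Hilbert--Schmidt inner product.

\begin{corollary}\label{honest}
The formulas
$$\cZ(Y)=\operatorname{End}V(Y),\qquad \cZ(W)(x)=Z(W)\,x\,Z(W)^*$$
define a unitary TQFT with $\dim\cZ(S^n)=1$. Its value on a closed $(n+1)$-manifold $W$ is the ordinary limit of $|Z_L(W)|^2$.
\end{corollary}

\begin{proof}
The errors vanish in the limit, and the phases cancel. For the last statement, choose any $L'$ between $L$ and $2L$ for each $L$. Replacing $L$ by $L'$ in all lattices, gates, projections and surgery unitaries gives another admissible set of choices. So $|Z_{L'}(W)|\approx|Z_L(W)|$. Take $L'$ to maximize the difference, and sum over dyadic intervals. This shows that the sequence is Cauchy.
\end{proof}

We finally compare $V_L(Y)$ with the Hamiltonian on $Y$, about which nothing has been assumed.

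\begin{theorem}\label{ground}
There are real numbers $E_L$ such that $H_{K_L}-E_L$ is negligible on $V_L(Y)$. Suppose further that $H_{K_L}$ has a spectral gap bounded away from zero, and that the span $G_L\ne0$ of the eigenvectors below it consists of locally vacuum vectors. Then $G_L$ and $V_L(Y)$ coincide up to negligible error.
\end{theorem}

\begin{proof}
Choose finitely many triples of discs $D\subset D'\subset D''$, each interior to the next, so that for large $L$ every $h_v$ is supported in some $D$. Subtract from $h_v$ its vacuum expectation, and let $E_L$ be the sum of these expectations. For a unit vector $\xi\in V_L(Y)$ we have
$$\norm{(H_{K_L}-E_L)\xi}^2=\sum_v\sum_w\langle\xi,h_vh_w\xi\rangle.$$
Fix $v$, and embed a neighborhood of its disc $D''$ in a sphere. Terms with $h_w$ supported in $D''$ have the same value as on the sphere. Any other $h_w$ misses $D'$, so its term is negligible by Lemma \ref{scalar}(iii), and the same holds on the sphere. On the sphere the whole sum over $w$ vanishes, since $\Omega$ is an eigenvector. The errors are uniform and there are $O(L^{2n})$ terms, so the first statement follows.

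Under the further hypothesis, $G_L$ lies negligibly close to a subspace of $V_L(Y)$. So $E_L$ is negligibly close to an eigenvalue below the gap, and stays away from those above it. By the first statement, $V_L(Y)$ then lies negligibly close to $G_L$.
\end{proof}

\section{Remarks}

\begin{itemize}
\item The path in Definition \ref{liquid} exists whenever the Hamiltonians on spheres are uniformly gapped and their unique ground states differ by a unitary acting near the move. One conjugates by a path of such unitaries, and then interpolates linearly between two Hamiltonians with the same ground state. This is the situation for the toric code and for string-nets \cite{KRV}.

\item There are examples with noncommuting terms in every dimension, such as the deformed toric code of \cite{CC}. Put a sign $z_e$ on each edge. Give each flat configuration the amplitude $\exp(\frac12\sum\beta_ez_e)$, where $1/\beta_e$ is twice the larger valence of the ends of $e$. The Hamiltonian penalizes nonflat triangles. On flat configurations it is the heat-bath generator of the Ising model with couplings $\beta_e$, whose gap is at least $1/2$ by path coupling \cite{LP}. For a move, switch off the nearby $\beta_e$, use the previous remark, and switch them on again.

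\item Theorem \ref{main} gives projective unitary representations of all mapping class groups of $n$-manifolds. It also constrains the degeneracies. For a closed $(n-2)$-manifold $X$, reduce $\cZ$ along $X\times S^1$ and apply the two-dimensional classification \cite{DJ,Sa}. This gives finitely many $\lambda_i>0$ such that
$$\bigl(\dim V(\Sigma_g\times X)\bigr)^2=\sum_i\lambda_i^{g-1}\qquad\text{for all }g.$$

\item One does not expect to remove the phases in Theorem \ref{main}, since chiral theories have a framing anomaly. Nothing in our hypotheses is meant to exclude chiral phases, but we have not verified Definition \ref{liquid} for a chiral model.

\item The extra hypothesis of Theorem \ref{ground} says that the system on $Y$ is gapped and is in the same phase as on the sphere. We do not derive it from Definition \ref{liquid}. We also do not treat fermions, or degenerate ground states on the sphere. The latter should correspond to the direct sums of \cite{Sa}.
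\end{itemize}

\end{document}
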